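\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\g{\gamma}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cG{\mathcal G}
\def\dv{\operatorname{div}}
\def\prf{\noindent{\bf Proof:\ }}
\def\prfe{\hspace*{\fill}$\bullet$\par\smallskip}
\def\assertion#1#2{\par\smallskip\noindent{\bf Assertion #1:} {\em #2}\par\smallskip}

\title{Binary stars on circular orbits in general relativity\\ and the quadrupole formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study solutions of the Einstein-Euler system in which two stars revolve around each other on circular orbits. The Newtonian counterparts go back to Lichtenstein. In general relativity the orbit has to be sustained by standing gravitational waves, the reduced field equations change type, and such stars have so far only been computed numerically. By deforming the level surfaces of two spherical stars we prove that they exist if the separation and the speed of light are large. The mass ratio is arbitrary, and the equations of state may be discontinuous. The solutions exist for all times on a region which extends any prescribed number of wavelengths beyond the light cylinder. There the waves obey Einstein's quadrupole formula in its half-retarded, half-advanced form. We also obtain asymptotically flat data for which the stars complete any prescribed number of orbits.
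\end{abstract}

\section{Introduction}

In general relativity a star is usually modelled as a perfect fluid with mass density $\rho$, pressure $p$, and four-velocity $U$ on a spacetime with Lorentz metric $g$. We use coordinates $(x^0,x)=(ct,x)$, where $c$ is the speed of light, and units in which the gravitational constant is one. The unknowns obey the Einstein-Euler system
\begin{equation}\label{ee}
G^{\alpha\beta}=\frac{8\pi}{c^2}\,T^{\alpha\beta},\qquad
T^{\alpha\beta}=\Bigl(\rho+\frac p{c^2}\Bigr)U^\alpha U^\beta+\frac p{c^2}\,g^{\alpha\beta},\qquad g(U,U)=-1,
\end{equation}
together with an equation of state. Here $G$ is the Einstein tensor, Greek indices run from $0$ to $3$, and Latin indices from $1$ to $3$.

We are concerned with two stars which circle each other rigidly with angular velocity $\omega$. Such a motion is invariant under the flow of the helical vector field
\[
k:=\partial_0+\frac\omega c\,\partial_\varphi,\qquad \partial_\varphi:=x^1\partial_2-x^2\partial_1 .
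\]
For Newtonian fluids its existence was proved by {\sc Lichtenstein}, cf.\ \cite{L}. A relativistic binary which is left to itself radiates and spirals in. {\sc Blackburn} and {\sc Detweiler} \cite{BD} proposed that circular orbits exist nevertheless if incoming waves make up for the loss, and this picture underlies quasi-equilibrium models of binary neutron stars \cite{FUS,Y}. Standing waves which fill all of space have infinite energy and are incompatible with the usual asymptotic flatness, cf.\ \cite{K}. The model is therefore used, and computed, on a finite region which reaches into the wave zone.

Whether (\ref{ee}) has such solutions has remained open, cf.\ \cite{BHS,BS,BiS}. The field $k$ turns spacelike at the light cylinder, at distance about $c/\omega$ from the axis, so the symmetry reduces (\ref{ee}) to a quasilinear system of mixed type with free boundaries. The available theorems concern linear equations \cite{BiS,T} and scalar model theories of gravity \cite{BHS,BS}. The numerical iteration for fluid stars in \cite{Y} converges only within about one wavelength of the stars. A related question is the validity of the quadrupole formula for gravitationally bound sources. Its derivations are formal, as was stressed in \cite{E}. Rigorous analogues exist for electromagnetism and scalar gravity \cite{BKRR}, but we know of no proof for exact solutions of (\ref{ee}).

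We show that any two spherical Newtonian stars can be put on a wide circular orbit in general relativity, provided $c$ is large. The solution exists for all $t$ and $|x|<Nc/\omega$, where $N$ is prescribed arbitrarily, and it satisfies the quadrupole formula in the wave zone. We do not continue the helical symmetry to spatial infinity, and we do not treat the inspiral.

The starting point is the method by which {\sc Rein} \cite{R}, following {\sc Lichtenstein} and {\sc Heilig} \cite{H1}, constructed axially symmetric galaxies. The unknown is a deformation of the level surfaces of a spherical solution. The linearized problem is then a compact perturbation of the identity, and spherical harmonics show that it is invertible. We deform each star in this way. The harmonics of degree one, which \cite{R} excludes by symmetry, now determine the positions of the stars and produce Kepler's third law. The deformation also makes the Newtonian problem differentiable when the density is discontinuous. The relativistic corrections then only have to be small and compact, so that Schauder's theorem can take the place of the implicit function theorem.

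The second ingredient deals with the change of type. Between the stars and the light cylinder lies a long vacuum region in which the equations are elliptic. As one moves outward through it, the field becomes analytic in the angles on a wider and wider complex strip. We spend this analyticity to cross the light cylinder, treating the radius as the evolution variable. In norms which record both the gain and the loss, the reduced wave operator has a right inverse which gains two derivatives, uniformly in $c$. The field equations can then be solved by contraction.

The paper is arranged as follows. Section~2 states the theorem and derives it from three propositions. These concern the field equations, the linearized deformation problem, and the wave zone, and they are proved in Sections 3, 4, and 5. Section~6 treats asymptotically flat data.

We end with further related work and the sources of our tools. The use of $1/c$ as a perturbation parameter for rotating relativistic bodies is due to {\sc Heilig} \cite{H2}, cf.\ also \cite{AKR}; those solutions are stationary and axially symmetric. Newtonian binaries were also constructed in \cite{CPD,M}, and \cite{Hi} inserts a black hole of small mass along a geodesic of a given spacetime. The time symmetric Green's function is the one used in \cite{BHS,BS,Y}. Our weighted estimates combine {\sc Agmon's} method \cite{A} with the shrinking strip of the abstract Cauchy-Kovalevskaya theorem \cite{N}. Restoring the harmonic gauge by a homogeneous solution is modelled on \cite{BlD}, and the virial identity in Section~5 is the classical one from \cite{LL}.

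\section{The main result}

Throughout, $\e:=1/c$ and $\nu:=\e\omega$. We write $\eta$ for the Minkowski metric, $B_r$ for the open ball of radius $r$ about $0\in\R^3$, $\hat y:=y/|y|$, and $e_1:=(1,0,0)$. A function on a subset of $\R^3$ is called {\em even} if it is even in $x^2$ and in $x^3$. Let
\[
V[\rho](x):=\int\frac{\rho(y)}{|x-y|}\,dy,\qquad f^\sharp(y):=f(y)-f(0)-y\cdot\nabla f(0).
\]
The stars carry a label $A=1,2$, which we drop when only one of them is considered. Each has its own equation of state, given in the parametric form
\[
\rho=F(u),\qquad p=P(u):=\int_0^uF(s)\,ds ,
\]
and we assume:
\begin{itemize}
\item[($F1$)] $F:\R\to[0,\infty[$ is nondecreasing and left continuous, and $F(u)>0$ if and only if $u>0$.
\item[($F2$)] The equation $\Delta u_0=-4\pi F(u_0)$ has a radial solution $u_0\in C^{1,1}(\R^3)$ with $\{u_0>0\}=B_{r_*}$ for some $0<r_*<\infty$, and $F$ is $C^1$ near $u_c:=u_0(0)$.
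\end{itemize}

\noindent{\bf Remark:} The polytropes $F(u)=\mathrm{const}\cdot u_+^n$ with $0\le n<5$ satisfy these assumptions for every $u_c>0$. The case $n=0$ is the homogeneous liquid. Phase transitions away from the center are allowed, and the spherical stars need not be stable.

\smallskip
Let $\rho_0:=F(u_0)$. Since $u_0'(r)=-4\pi r^{-2}\int_0^rs^2\rho_0\,ds$, we have
\begin{equation}\label{u0}
u_0=u_c+V[\rho_0]^\sharp,\qquad -u_0'(r)\ge r/C\ \ \mbox{for}\ 0\le r\le r_*+1 .
\end{equation}
With $M_A:=\int\rho_{0,A}\,dx$ and $M:=M_1+M_2$, the Kepler separation and the Kepler positions on the $x^1$-axis are
\[
d:=(M/\omega^2)^{1/3},\qquad z^*=(z_1^*,z_2^*):=(-M_2,M_1)\,d/M .
\]

\noindent{\bf Theorem:}
{\em There are constants $\omega_0,C_*>0$, depending only on the two spherical stars, with the following property. For all $0<\omega<\omega_0$ and $N\ge1$ there is $c_0$ such that for $c>c_0$ the system (\ref{ee}) has a solution on $\R\times B_R$, $R:=Nc/\omega$, for which the following holds:
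\begin{itemize}
\item[{\rm(i)}] $g,\rho,p$ are invariant under the flow of $k$ and under the reflections $x^3\mapsto-x^3$ and $(x^0,x^2)\mapsto(-x^0,-x^2)$. On the support of $\rho$ the field $k$ is timelike and parallel to $U$.
\item[{\rm(ii)}] At $t=0$ the set $\{\rho>0\}$ has exactly two components,
\[
\{z_Ae_1+y\mid |y|<r_{*,A}+\zeta_A(\hat y)\},\qquad |z-z^*|\le C_*,\quad\|\zeta_A\|_\infty\le C_*\omega^2 .
\]
Star $A$ obeys the equation of state $F_A$ and has the pressure $P_A(u_{c,A})$ at $z_Ae_1$. Its density differs from $\rho_{0,A}(\cdot-z_Ae_1)$ by at most $C_*\omega^2$ in $L^1$.
\item[{\rm(iii)}] The metric is of class $W^{2,6}_{loc}\cap C^{1,1/2}_{loc}$ and smooth outside the stars. The coordinates are harmonic, and $g-\eta=O(c^{-2})$ uniformly. As $c\to\infty$, $c^2(g_{\alpha\beta}-\eta_{\alpha\beta})-2V[\rho]\delta_{\alpha\beta}\to0$ in $C^1$ near the stars.
\item[{\rm(iv)}] Let $\bar h^{\alpha\beta}:=\eta^{\alpha\beta}-\sqrt{|g|}\,g^{\alpha\beta}$ and $I^{ij}(t):=\int\rho(t,x)\,x^ix^j\,dx$. For $c/\omega\le|x|<R$,
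\[
\bar h^{ij}(t,x)=\frac1{c^4|x|}\Bigl(\ddot I^{ij}(t-|x|/c)+\ddot I^{ij}(t+|x|/c)\Bigr)+O(c^{-11/2}).
\]
This may be differentiated any number of times, and each derivative $\partial_\alpha$ improves the error by a factor $c^{-1}$.
\end{itemize}
The constants in {\rm(iii)} and {\rm(iv)} depend on $\omega$ and $N$.}

\smallskip
We first reduce the system. If $g,\rho,p$ are invariant under $k$ and $U=k/\sqrt{-g(k,k)}$, then the identity $2\nabla_kk=-\nabla g(k,k)$ gives
\[
\nabla_\beta T^{\alpha\beta}=\e^2\bigl(\nabla^\alpha p+(\rho+\e^2p)\nabla^\alpha\Psi\bigr),\qquad
\Psi:=\frac1{2\e^2}\log\bigl(-g(k,k)\bigr).
\]
The Euler equations thus amount to the following equation on the slice $t=0$:
\begin{equation}\label{hyd}
\nabla p+(\rho+\e^2p)\nabla\Psi=0 .
\end{equation}
For the metric we write
\[
\sqrt{|g|}\,g^{\alpha\beta}=\eta^{\alpha\beta}+\e^2\g^{\alpha\beta},\qquad w^\alpha:=\partial_\beta\g^{\alpha\beta}.
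\]
The Landau-Lifshitz form of the Einstein tensor \cite[\S96]{LL} reads
\begin{equation}\label{ll}
2|g|G^{\alpha\beta}=\e^2\bigl(\Box\g^{\alpha\beta}-\partial^\alpha w^\beta-\partial^\beta w^\alpha+\eta^{\alpha\beta}\partial_\kappa w^\kappa\bigr)-\e^4\cN^{\alpha\beta}(\g).
\end{equation}
Here $\Box=-\partial_0^2+\Delta$, and $\cN$ is a finite sum of terms $\g\,\partial^2\g$ and $b(\e^2\g)\,\partial\g\,\partial\g$ with functions $b$ which are analytic near $0$. The reduced field equations are
\begin{equation}\label{red}
\Box\g=16\pi|g|T+\e^2\cN(\g),
\end{equation}
where $T$ is formed from $\rho$, $p$, $g$, and $k$.

Next we define the deformations of one star. Choose $u_1\in\,]0,u_c[$ such that $F$ is $C^1$ near $[u_1,u_c]$, and define $r_1$ by $u_0(r_1)=u_1$. Put
\[
D:=\overline B_{r_*+1},\qquad \Sigma:=\{r_1\le|y|\le r_*\},\qquad F^{\rm in}:=(F-F(u_1))_+ .
\]
Let $\mu=-d\rho_0$ be the measure on $[0,r_*]$ with $\rho_0(r)=\mu(]r,r_*])$. It equals $F'(u_0)|u_0'|\,dr$ on $[0,r_1]$. Let $Z$ be the space of pairs $\xi=(v,\zeta)$ of even functions $v\in C(D)$, $\zeta\in C(\Sigma)$, with the supremum norm. For small $\xi$ and $y\in D$ we set
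\begin{align*}
\rho_\xi(y)&:=F^{\rm in}(u_0(y)+v(y))+\int_{[r_1,r_*]}{\bf 1}\{|y|<r+\zeta(r\hat y)\}\,d\mu(r),\\
p_\xi(y)&:=P(u_0(y)+v(y)),
\end{align*}
and we extend both functions by zero. For $\xi=0$ this gives back the spherical star. The outer layers are moved by the map $y\mapsto y+\zeta(y)\hat y$, while in the core, where the level surfaces degenerate and $F$ is regular, $u_0$ is perturbed additively. For even $f\in C(D)$ let
\[
\iota f:=\bigl(f,\ f|_\Sigma/|u_0'|\bigr)\in Z .
\]
The norm $\|\cdot\|_{\rm Lip}$ is the sum of the supremum and the Lipschitz constant.

\begin{lemma}\label{level}
Let $u$ be even on $D$ with $\|u-u_0\|_{\rm Lip}$ sufficiently small. For $y\in\Sigma$ there is exactly one point $y+\zeta[u](y)\hat y$ on the ray from $0$ through $y$ at which $u$ takes the value $u_0(y)$. Put $\Phi[u]:=(u-u_0,\zeta[u])\in Z$. Then:
\begin{itemize}
\item[{\rm(a)}] $\zeta[u]$ is Lipschitz, uniformly in $u$, and $\|\Phi[u]-\Phi[\tilde u]\|\le C\|u-\tilde u\|_\infty$.
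\item[{\rm(b)}] $\|\Phi[u]-\iota(u-u_0)\|\le C\|u-u_0\|_{\rm Lip}\|u-u_0\|_\infty$.
\item[{\rm(c)}] For $\xi=\Phi[u]$ we have $\rho_\xi=F(u)$ and $p_\xi=P(u)$.
\end{itemize}
\end{lemma}
\prf We have $u>u_1$ on $B_{r_1/2}$ and $u<0$ on $\partial D$. In between, $u$ decreases along rays at a rate which by (\ref{u0}) is bounded below. This gives existence, uniqueness, and (a). For (b) expand both sides of
\[
u_0(y+\zeta\hat y)-u_0(y)=-(u-u_0)(y+\zeta\hat y)
\]
in $\zeta$, using $u_0\in C^{1,1}$. Finally, $|y|<r+\zeta(r\hat y)$ is equivalent to $u(y)>u_0(r)$. Hence the integral in $\rho_\xi$ equals $F(\min(u(y),u_1))$, which proves (c). \prfe

\noindent{\bf Proof of the Theorem:}
We use two results which are proved below. Proposition~\ref{field} solves (\ref{red}) for given $\rho$ and $p$, identifies the limit of $\Psi$, and shows that (\ref{hyd}) implies $w=0$. Proposition~\ref{iso} provides for each star a compact operator $K$ on $Z$, with $id-K$ invertible, such that
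\begin{align}
\iota\bigl(V[\rho_\xi]-V[\rho_0]\bigr)^\sharp&=K\xi+o(\|\xi\|),\label{lin}\\
\|\rho_\xi-\rho_0\|_{L^1}+|\nabla V[\rho_\xi](0)|&\le C\|\xi\| ,\label{l1}
\end{align}
and it shows that $\xi\mapsto\rho_\xi\in L^6$ is continuous.

Consider the closed convex set
\[
\mathcal C:=\{(\xi_1,\xi_2,z)\in Z_1\times Z_2\times\R^2\mid \|\xi_A\|\le C_0\omega^2,\ |z-z^*|\le C_1\}.
\]
The constants $C_0,C_1$ will be fixed shortly. After that $\omega$ is taken small, and $\e$ is chosen last. With this order of choices, the constants $C$ and $C_2$ below depend only on the spherical stars.

For a point of $\mathcal C$ let $\rho:=\sum_A\rho_{\xi_A}(\cdot-z_Ae_1)$, and define $p$ in the same way. The two sets $z_Ae_1+D_A$ are disjoint and lie in a ball $B_{a/2}$ with $a=a(\omega)$. Let $\g$ be the solution from Proposition~\ref{field}, and let $\Psi_A(y):=\Psi(z_Ae_1+y)$ for $y\in D_A$. Define
\[
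\vartheta(u):=\int_0^u\frac{F(s)}{F(s)+\e^2P(s)}\,ds,\qquad
u_A:=\vartheta^{-1}\bigl(\vartheta(u_c)-\Psi_A^\sharp\bigr),
\]
where the integrand is $1$ for $s\le0$. Since $P(s)\le sF(s)$, the function $\vartheta$ is a bijection of $\R$, and $\vartheta-id$ has Lipschitz norm $O(\e^2)$ on bounded intervals.

By Proposition~\ref{field}~(a), $\Psi_A$ differs from $-V[\rho_{\xi_A}]-W_A$ by at most $\omega^2$ in $C^1(D_A)$. Here, with $A'$ the label of the other star,
\[
W_A(y):=V[\rho_{\xi_{A'}}]\bigl(y+(z_A-z_{A'})e_1\bigr)+\tfrac12\omega^2\bigl((z_A+y^1)^2+(y^2)^2\bigr).
\]
Since $d^{-3}=\omega^2/M$, we have $|\nabla^2W_A|\le C\omega^2$ on $D_A$. Together with (\ref{u0}) this yields
\[
\bigl\|u_A-u_0-(V[\rho_{\xi_A}]-V[\rho_0])^\sharp\bigr\|_{\rm Lip}\le C\omega^2 .
\]
As $V$ maps $L^6(D)$ boundedly into $C^1(D)$, the norm $\|u_A-u_0\|_{\rm Lip}$ tends to zero with $\omega$. By (\ref{lin}), $\|u_A-u_0\|_\infty\le C(C_0+1)\omega^2$. Lemma~\ref{level}~(b) and (\ref{lin}) therefore give
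\begin{equation}\label{e1}
\|\Phi[u_A]-K_A\xi_A\|\le C_2\omega^2 .
\end{equation}

Now consider the forces $f_A:=-\partial_1\Psi_A(0)$. By (\ref{l1}) and Newton's theorem for the spherical densities, $f=(f_1,f_2)$ differs by at most $C(C_0+1)\omega^2$ from
\[
\mathcal F(z):=\Bigl(\omega^2z_1+\frac{M_2}{(z_2-z_1)^2},\ \omega^2z_2-\frac{M_1}{(z_2-z_1)^2}\Bigr).
\]
We have $\mathcal F(z^*)=0$, $D^2\mathcal F=O(d^{-4})$, and $D\mathcal F(z^*)=\omega^2\mathsf M$, where
\[
\mathsf M:=\frac1M\begin{pmatrix}M+2M_2&-2M_2\\-2M_1&M+2M_1\end{pmatrix},\qquad\det\mathsf M=3 .
\]
Hence, after enlarging $C_2$,
\begin{equation}\label{e2}
|f-\omega^2\mathsf M(z-z^*)|\le C_2(C_0+1)\omega^2 .
\end{equation}

Choose $C_0:=C_2\max_A\|(id-K_A)^{-1}\|$ and $C_1:=C_2(C_0+1)\|\mathsf M^{-1}\|$. By (\ref{e1}) and (\ref{e2}) the map
\[
\xi_A\mapsto(id-K_A)^{-1}\bigl(\Phi[u_A]-K_A\xi_A\bigr),\qquad z\mapsto z-\omega^{-2}\mathsf M^{-1}f
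\]
sends $\mathcal C$ into itself. It is continuous, because $(\rho,p)\in L^6$ depends continuously on the point of $\mathcal C$ and $\Psi\in C^1$ depends continuously on $(\rho,p)$. Its range is precompact, because the $\Phi[u_A]$ are uniformly Lipschitz and $K_A$ is compact. By Schauder's theorem it has a fixed point.

At the fixed point $\xi_A=\Phi[u_A]$ and $f=0$. By Lemma~\ref{level}~(c), star $A$ has density $F(u_A)$ and pressure $P(u_A)$. Since $\Psi$ is even, $f=0$ means that $\nabla\Psi_A(0)=0$, so that $\vartheta(u_A)+\Psi_A$ is constant. The chain rule for Lipschitz functions now gives (\ref{hyd}). By Proposition~\ref{field}~(b), $w=0$, and (\ref{ll}) and (\ref{red}) combine to (\ref{ee}). Statements (i)--(iii) follow from the construction and Proposition~\ref{field}, with $\zeta_A$ the displacement of the sphere $|y|=r_*$. Statement (iv) is Proposition~\ref{quad}. \prfe

\noindent{\bf Remark:}
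\begin{itemize}
\item[(a)] The main term in (iv) is of exact order $c^{-5}$. Indeed,
\[
\ddot I^{11}(t)=-\ddot I^{22}(t)=-2\omega^2q_0\cos2\omega t,\qquad q_0:=I^{11}(0)-I^{22}(0),
\]
and by (ii), $q_0\sim M_1M_2d^2/M$ as $\omega\to0$. This term is Einstein's retarded wave $2c^{-4}\ddot I^{ij}(t-|x|/c)/|x|$ plus a free wave which is regular at $x=0$. The free wave is the incoming radiation of \cite{BD}.
\item[(b)] If $(g,\rho,p)$ solves (\ref{ee}), then $(\lambda^2g,\lambda^{-2}c^{-2}\rho,\lambda^{-2}c^{-4}p)$ solves it with $c=1$. For two polytropes of the same index, $\lambda$ can be chosen so that the new equations of state do not depend on $c$. The theorem then describes stars of small compactness with fixed equations of state and fixed speed of light.
\item[(c)] The threshold $c_0$ grows with $N$. Whether some binary extends to a helically symmetric solution on all of $\R^4$ is not decided here. We make no claim of uniqueness.
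\end{itemize}

\section{The reduced field equations}
In this section $\omega>0$, $N\ge1$, $a\ge2$, and $m_0>0$ are fixed. Constants may depend on them, but not on $\e$. Let $\mathcal D$ be the set of pairs $(\rho,p)$ of even measurable functions with values in $[0,m_0]$ which vanish outside $B_{a/2}$. We prove:

\begin{prop}\label{field}
For small $\e$ one can assign to each $(\rho,p)\in\mathcal D$ a solution $\g\in W^{2,6}_{loc}$ of (\ref{red}) on $\R\times B_R$. It has the symmetries in part {\rm(i)} of the Theorem, it is bounded uniformly in $\e$, and it is smooth outside the supports of $\rho$ and $p$. Moreover:
\begin{itemize}
\item[{\rm(a)}] On $t=0$ the map $(\rho,p)\mapsto\g$ is continuous from $L^6$ to $C^1(\overline B_a)$. As $\e\to0$,
\[
\g+4V[\rho]\,\partial_0\otimes\partial_0\to0,\qquad \Psi+V[\rho]+\tfrac12\omega^2\bigl((x^1)^2+(x^2)^2\bigr)\to0
\]
in $C^1(\overline B_a)$, uniformly on $\mathcal D$.
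\item[{\rm(b)}] If (\ref{hyd}) holds, then $w=0$.
\end{itemize}
\end{prop}

We identify a tensor field which is invariant under $k$ with its restriction to $t=0$. Then $\partial_0=-\nu\cL$, where $\cL$ is the Lie derivative along $\partial_\varphi$. The wave operator and the divergence become
\[
\Box_\nu:=\Delta-\nu^2\cL^2,\qquad (\dv_\nu\g)^\alpha:=\partial_j\g^{\alpha j}-\nu(\cL\g)^{\alpha0}.
\]
Tensors are written in Cartesian components and measured in the Euclidean norm. We expand each component in spherical harmonics, write $f_\ell$ for the part of degree $\ell$, and put $\Lambda f_\ell:=\ell f_\ell$. The operator $\cL$ is skew-symmetric and commutes with $\Lambda$. For tensors of rank at most two, its eigenvalues on degree $\ell$ have the form $\pm im$ with integers $0\le m\le\ell+2$. We also use the projections $\pi_J$, $J=0,1,\dots$, onto the isotypic components for the action of $SO(3)$ on tensor fields. They commute with $\Lambda$ and $\cL$, and for rank $n$ the range of $\pi_J$ involves only degrees with $|\ell-J|\le n$.

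The first lemma will be used to impose the gauge condition on a sphere.

\begin{lemma}\label{corr}
There are a number $\delta\in\,]0,1/8]$ and a bounded linear map $\mathcal T$, from four-vector fields in $H^{1/2}(S^2)$ to symmetric tensor fields in $H^2(B_1)$, such that $\Box_\delta\mathcal T\mathsf b=0$ in $B_1$ and $\dv_\delta\mathcal T\mathsf b=\mathsf b$ on $S^2$. It commutes with the $\pi_J$ and with the two reflections.
\end{lemma}
\prf Consider $\mathcal B_\delta\Theta:=(\Box_\delta\Theta,\dv_\delta\Theta|_{S^2})$ as a map from $H^2(B_1)$ to $L^2(B_1)\times H^{1/2}(S^2)$. We claim that $\mathcal B_0$ is onto. By solving a Dirichlet problem and extending the boundary data harmonically, this reduces to the following task: given harmonic functions $h^\alpha\in H^1(B_1)$, find a harmonic symmetric $\Theta\in H^2(B_1)$ with $\partial_j\Theta^{\alpha j}=h^\alpha$.

For a homogeneous harmonic polynomial $h$ of degree $\ell$ let
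\[
A^j[h]:=\frac{2\ell+1}{(\ell+1)(2\ell+3)}\Bigl(x^jh-\frac{|x|^2}{2\ell+1}\partial_jh\Bigr).
\]
This is harmonic of degree $\ell+1$, and $\partial_jA^j[h]=h$. In $L^2(S^2)$ we have $\|A^j[h]\|\le C\|h\|/(\ell+1)$. For harmonic functions $\|h\|^2_{H^s(B_1)}$ is comparable to $\sum(1+\ell)^{2s-1}\|h_\ell\|^2_{L^2(S^2)}$, so $A^j$ gains one derivative. Put $\Theta^{00}:=0$ and $\Theta^{0j}:=A^j[h^0]$. For the spatial part we use Belinfante's symmetrization:
\begin{align*}
S^{ijl}&:=A^l\bigl[A^j[h^i]-A^i[h^j]\bigr],\\
\Theta^{ij}&:=A^j[h^i]-\tfrac12\partial_l\bigl(S^{ijl}-S^{ilj}-S^{jli}\bigr).
\end{align*}
The last bracket is antisymmetric in $j,l$, so $\partial_j\Theta^{ij}=h^i$. Its part antisymmetric in $i,j$ is $S^{ijl}$, so $\Theta^{ij}=\Theta^{ji}$. This proves the claim.

Hence $\mathcal B_\delta$ is onto for small $\delta$. With $O(3)$-invariant Hilbert norms let $\mathcal T\mathsf b:=\mathcal B_\delta^*(\mathcal B_\delta\mathcal B_\delta^*)^{-1}(0,\mathsf b)$. The $\pi_J$ and the reflections are self-adjoint and commute with $\mathcal B_\delta$, so they commute with $\mathcal T$. \prfe

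We fix this $\delta$ and put $L:=\delta/\nu$. We call $B_L$ the near zone and $L\le r\le R=N/\nu$ the wave zone, where $r=|x|$. Let
\[
\kappa:=2+4N^2,\qquad \sigma_*:=2+(\kappa+1)\log(N/\delta).
\]
Define a Lipschitz function $\sigma$ on $[0,R]$ as follows. It vanishes on $[0,a/2]$. Then it grows with $r\sigma'=1/4$ until it reaches $\sigma_*$, and it keeps this value up to $r=L$. In the wave zone $r\sigma'=-(\kappa+1)$, so that $\sigma\ge2$ there. The growth ends at a radius which does not depend on $\e$. We take $\e$ so small that this radius and $3a$ are less than $L/2$. Set
\[
|f|_s(r):=\bigl\|e^{\sigma(r)\Lambda}(1+\Lambda)^sf(r\,\cdot)\bigr\|_{L^2(S^2)},\qquad
\|f\|_{(\lambda)}^2:=\int_0^R\langle r\rangle^{2\lambda}|f|_0^2\,r^2dr ,
\]
where $\langle r\rangle:=(1+r^2)^{1/2}$. A further subscript $L$ restricts the integral to $r<L$. Fix $\chi\in C_c^\infty(B_{2a})$ with $\chi=1$ on $B_a$. Let $X$ and $Y$ be the Banach spaces of symmetric tensor fields on $B_R$ which are invariant under the two reflections and have finite norm
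\[
\|\g\|_X:=\sum_{i=0}^2\|\nabla^i\g\|_{(i-3/4)}+\|\chi\nabla^2\g\|_{L^6},\qquad
\|f\|_Y:=\|f\|_{(5/4)}+\|\chi f\|_{L^6}.
\]

Write $\mathsf D:=r\partial_r$. We have $r\partial_j=\hat x^j\mathsf D+\nabla^{S^2}_j$. Multiplication by $\hat x^j$ and the operator $\nabla^{S^2}_j$ change the degree by one, and $\sigma\le\sigma_*$. Hence for $r\ge a/2$ and $n\le2$,
\begin{equation}\label{equiv}
\sum_{i\le n}r^i|\nabla^if|_0\quad\mbox{is comparable to}\quad\sum_{i+s\le n}|\mathsf D^if|_s .
\end{equation}
Since $\nu r\le N$, time derivatives obey the same bounds as spatial ones, and $\partial$ will denote either. The one-dimensional trace inequality in the variable $\log r$, applied to each degree, gives
\begin{equation}\label{trace}
r^{3/4}|\g|_{3/2}+r^{7/4}|\partial\g|_{1/2}\le C\sum_{i=0}^2\|\nabla^i\g\|_{(i-3/4)},\qquad r\ge a/2 .
\end{equation}
For $r\le L$ the norms on the right may be restricted to the near zone. In particular, $|\g|\le C\langle r\rangle^{-3/4}\|\g\|_X$ pointwise.

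\begin{lemma}\label{prod}
For any value $\sigma\ge0$ of the weight,
\begin{equation}\label{pr}
|fh|_0\le C|f|_{3/2}|h|_0,\qquad |fh|_0\le C|f|_{1/2}|h|_1 .
\end{equation}
For $\g,\tilde\g$ in a fixed ball of $X$ and small $\e$,
\begin{equation}\label{nl}
\|\cN(\g)-\cN(\tilde\g)\|_{(2)}+\|\chi(\cN(\g)-\cN(\tilde\g))\|_{L^6}\le C\|\g-\tilde\g\|_X .
\end{equation}
\end{lemma}
\prf Multiplication by $f_\ell$ changes the degree by at most $\ell$. So for finite sums of harmonics $h,\tilde h$ the function
\[
z\mapsto e^{-\ell z}\bigl(e^{z\Lambda}(f_\ell\,e^{-z\Lambda}h),\tilde h\bigr)_{L^2(S^2)}
\]
is a polynomial in $e^{-z}$. It is bounded by $\|f_\ell\|_\infty\|h\|\|\tilde h\|$ for imaginary $z$, and by the maximum principle also for $z=\sigma$. Since $\|f_\ell\|_\infty\le(2\ell+1)^{1/2}\|f_\ell\|_{L^2}$, we get
\[
|f_\ell h|_0\le(2\ell+1)^{1/2}|f_\ell|_0|h|_0 .
\]
Summation over $\ell$ gives the first estimate in (\ref{pr}). For the second write $fh=\sum f_\ell h_{\ge\ell}+\sum h_\ell f_{>\ell}$. Then
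\[
|fh|_0\le C\sum(1+\ell)^{-1/2}|f_\ell|_0\,|h|_1+C\sum|h_\ell|_0\,|f|_{1/2}\le C|f|_{1/2}|h|_1 .
\]

For $r\ge a/2$, (\ref{equiv})--(\ref{pr}) bound $\g\,\partial^2\tilde\g$ and $\partial\g\,\partial\tilde\g$ in $\|\cdot\|_{(2)}$ by $C\|\g\|_X\|\tilde\g\|_X$. For $r\le a/2$ the same bound follows from Sobolev's inequality. It also holds for the $L^6$ norm of $\chi$ times these products, because $\chi\partial\g\in W^{1,6}\subset L^\infty$ and $\partial\tilde\g\in L^6(B_{2a})$. Finally we expand $b(\e^2\g)$ in a power series. By (\ref{trace}) and (\ref{pr}), multiplication by it is a bounded operator for these norms, with Lipschitz dependence on $\g$. \prfe

For $f$ supported in $\overline B_L$ let $\cG_0f$ be the half-retarded, half-advanced solution of $\Box_\nu\g=f$. On the eigenspace $-\cL^2=m^2$ it is given by convolution with $-\cos(m\nu|x|)/(4\pi|x|)$. Thus $\cG_0$ commutes with $\dv_\nu$, with $\Lambda$, and with the reflections, and it acts separately on the blocks $f^{00}$, $f^{0j}$, $f^{ij}$.

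\begin{lemma}\label{near}
Let $f$ have rank at most two. Let $\lambda=1/4$, or let $\lambda=1$ and $f$ have no part of degree zero. Then
\[
\sum_{i=0}^2\|\nabla^i\cG_0f\|_{(i-1+\lambda),L}\le C\|f\|_{(1+\lambda)} .
\]
\end{lemma}
\prf First let $f$ belong to a single pair $(\ell,m)$, and put $\g:=\cG_0f$. For $r\ge L$ the radial dependence of $\g$ is $r^{-\ell-1}$ if $m=0$, and $r^{-1/2}{\rm Y}_{\ell+1/2}(m\nu r)$ otherwise. The Bessel function ${\rm Y}_{\ell+1/2}$ is negative and increasing on $]0,\ell+\frac12]$, cf.\ \cite[(10.21.3)]{DLMF}. For $r\le L$ we have $m\nu r\le\delta(\ell+2)\le\frac12(\ell+\frac12)$. Hence $\mathsf D\g=-q\g$ at $r=L$ with some $q\ge\frac12$.

Let $\phi:=\langle r\rangle^\lambda e^{\sigma\ell}$ and $\psi:=\phi\g$, and let $\|\cdot\|$ be the norm of $L^2(B_L)$. Hardy's inequality with boundary term gives
\begin{equation}\label{hardy}
Q:=\|\nabla\psi\|^2+\frac qL\int_{\partial B_L}|\psi|^2\ \ge\ (\ell+\tfrac12)^2\|\psi/r\|^2 .
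\end{equation}
We multiply $\Delta\g+m^2\nu^2\g=f$ by $-\phi^2\g$ and integrate over $B_L$:
\[
Q-\|\psi\,\phi'/\phi\|^2-m^2\nu^2\|\psi\|^2\le\|r\phi f\|\,\|\psi/r\| .
\]
In both cases of the lemma, $|r\phi'/\phi|\le\ell/4+\lambda\le\frac56(\ell+\frac12)$. So the left side is at least $(1-\frac{25}{36}-\frac14)Q=Q/18$. It follows that
\[
(\ell+1)^2\|\phi\g/r\|+(\ell+1)\|\phi\,\partial_r\g\|\le C\|r\phi f\| ,
\]
and the equation gives the same bound for $\|r\phi\,\partial_r^2\g\|$. We sum the squares over $(\ell,m)$. By (\ref{equiv}) this proves the estimate for $r\ge a/2$, and it bounds $\g$ in $H^1(B_{3a})$. Since $\Box_\nu$ is uniformly elliptic on $B_{3a}$, the interior $H^2$ estimate covers $r\le a/2$. \prfe

In the wave zone we use the scale invariant norm
\[
[\g]^2:=\int_L^R\bigl(|\g|_2^2+|\mathsf D\g|_1^2+|\mathsf D^2\g|_0^2\bigr)\frac{dr}r .
\]
By (\ref{equiv}), $L^{3/4}[\g]$ is comparable to the contribution of this zone to $\|\g\|_X$.

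\begin{lemma}\label{wave}
For rank at most two, the solution of $\Box_\nu\g=f$ in the wave zone with given Cauchy data at $r=L$ satisfies
\[
[\g]^2\le C\Bigl(|\g|^2_{3/2}(L)+|\mathsf D\g|^2_{1/2}(L)+\int_L^R|r^2f|_0^2\,\frac{dr}r\Bigr).
\]
The same holds with $\sigma-1$ in place of $\sigma$.
\end{lemma}
\prf Each degree solves the linear ordinary differential equation
\[
\mathsf D^2\g_\ell+\mathsf D\g_\ell=\bigl(\ell(\ell+1)+\nu^2r^2\cL^2\bigr)\g_\ell+r^2f_\ell .
\]
Let $y:=(\ell+1)|\g_\ell|_0+|\mathsf D\g_\ell|_0$. Using $\nu r\le N$ and $\mathsf D\sigma=-(\kappa+1)$ we find
\[
\mathsf Dy\le\bigl(\kappa(\ell+1)-(\kappa+1)\ell\bigr)y+|r^2f_\ell|_0=(\kappa+1)y-(\ell+1)y+|r^2f_\ell|_0 .
\]
The variable $\log r$ ranges over an interval of fixed length $\log(N/\delta)$. Gronwall's and Young's inequalities give
\[
(\ell+1)^2\int_L^Ry^2\frac{dr}r\le C(\ell+1)y(L)^2+C\int_L^R|r^2f_\ell|_0^2\frac{dr}r .
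\]
The equation then bounds $\mathsf D^2\g_\ell$, and we sum over $\ell$. Only the derivative of $\sigma$ was used. \prfe

We now prove Proposition~\ref{field} in three steps.

\assertion{1}{There is a linear map $\cG:Y\to X$, bounded uniformly in $\e$, such that $\Box_\nu\cG f=f$ in $B_R$ and $\dv_\nu\cG f=0$ on $\partial B_L$.}
\prf Let $\g_0:=\cG_0({\bf 1}_{B_L}f)$ and $\mathsf b:=-\dv_\nu\g_0|_{\partial B_L}$, and put
\[
\Theta(x):=L\,\bigl(\mathcal T\,\mathsf b(L\,\cdot)\bigr)(x/L).
\]
Then $\Box_\nu\Theta=0$ in $B_L$ and $\dv_\nu\Theta=\mathsf b$ on $\partial B_L$. The fields $\nabla^i\pi_J\Theta$, $i\le2$, are mutually orthogonal on each sphere for different $J$, and they involve only degrees $\le J+4$. The field $\pi_J\mathsf b$ involves only degrees $\ge J-1$, and $\sigma\le\sigma(L)$. So Lemma~\ref{corr}, applied to each $\pi_J\mathsf b$, and scaling give
\begin{equation}\label{theta}
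\sum_{i=0}^2\|\nabla^i\Theta\|_{(i-3/4),L}\le CL^{7/4}|\mathsf b|_{1/2}(L).
\end{equation}
By (\ref{trace}) and Lemma~\ref{near} the right side is at most $C\|f\|_Y$. Define $\cG f:=\g_0+\Theta$ in $B_L$, and continue it by Lemma~\ref{wave} with matching Cauchy data, which are controlled by (\ref{trace}). This bounds the weighted $L^2$ norms of $\g=\cG f$. Next, $\Box_\nu(\chi\g)\in L^6$, and $\Box_\nu$ has a scalar elliptic principal part on $B_{3a}$. The interior $W^{2,6}$ estimate therefore bounds $\chi\nabla^2\g$. All steps commute with the reflections. \prfe

\assertion{2}{For small $\e$ the equation $\g=\cG\bigl(16\pi|g|T+\e^2\cN(\g)\bigr)$ has a unique solution in a fixed ball of $X$. It has the regularity stated in Proposition~\ref{field} and satisfies {\rm(a)}.}
\prf The term $|g|T$ is supported in $B_{a/2}$, where $\sigma=0$. It is linear in $(\rho,p)$, with coefficients which are smooth functions of $\e^2\g$, $\e$, and $x$, and it equals $\rho\,\partial_0\otimes\partial_0+O(\e)$. It is invariant under the reflections, since these map $k$ to $\pm k$. By (\ref{nl}) and Assertion~1, the right side of the equation maps a suitable fixed ball of $X$ into itself with Lipschitz constant $O(\e^2)$. The fixed point is Lipschitz in $(\rho,p)\in L^6$, and $X$ embeds into $W^{2,6}(B_a)\subset C^{1,1/2}(\overline B_a)$.

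For $r>a/2$ we have $\sigma>0$, so all angular derivatives of $\g$ are locally of class $H^2$. The matrix which multiplies $\partial_r^2\g$ in (\ref{red}) is $id+O(\e^2)$. Solving for $\partial_r^2\g$ and differentiating, we see that $\g$ is smooth there. In the vacuum part of $B_a$ the system is strongly elliptic, and smoothness follows from Schauder theory.

Consider any sequence $\e_n\to0$ and $(\rho_n,p_n)\in\mathcal D$. Along a subsequence, $\rho_n\rightharpoonup\rho$ in $L^6$, and $\g_n$ converges to some $\g$ weakly in $H^2_{loc}(\R^3)$ and strongly in $C^1(\overline B_a)$. The limit satisfies $\Delta\g=16\pi\rho\,\partial_0\otimes\partial_0$ and $\langle r\rangle^{-3/4}\g\in L^2(\R^3)$. By Liouville's theorem $\g=-4V[\rho]\,\partial_0\otimes\partial_0$. Since $V[\rho_n]\to V[\rho]$ in $C^1(\overline B_a)$, this proves the first limit in (a). The second follows from
\begin{align*}
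g_{\alpha\beta}&=\eta_{\alpha\beta}-\e^2\bigl(\g_{\alpha\beta}-\tfrac12\eta_{\alpha\beta}\g^\kappa{}_\kappa\bigr)+O(\e^4),\\
\Psi&=\tfrac14(\g^{00}+\g^{jj})-\tfrac12\omega^2\bigl((x^1)^2+(x^2)^2\bigr)+O(\e),
\end{align*}
which hold in $C^1(\overline B_a)$, with indices lowered by $\eta$. \prfe

\assertion{3}{If (\ref{hyd}) holds, then $w=\dv_\nu\g$ vanishes in $B_R$.}
\prf By (\ref{ll}) and (\ref{red}),
\[
2|g|(G-8\pi\e^2T)^{\alpha\beta}=-\e^2\bigl(\partial^\alpha w^\beta+\partial^\beta w^\alpha-\eta^{\alpha\beta}\partial_\kappa w^\kappa\bigr).
\]
The Bianchi identity holds in the sense of distributions for metrics in $W^{2,6}_{loc}\cap C^1$, as mollification shows. By (\ref{hyd}) the divergence of $T$ vanishes as well. Therefore
\[
\Box_\nu w=f,\qquad f\ \mbox{a finite sum of terms}\ \ \e^2b(\e^2\g)\,\partial\g\,\partial w .
\]
By Assertion~1, $w\in H_0^1(B_L)$. As in (\ref{hardy}) we have $\nu\|\cL w\|\le\frac12\|\nabla w\|$ in $L^2(B_L)$. Moreover $\partial\g$ is bounded in $H^1(B_L)$, and so in $L^3(B_L)$. Testing the equation with $w$ gives
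\[
\tfrac34\|\nabla w\|^2\le C\e^2\|\partial\g\|_{L^3}\|\partial w\|\,\|w\|_{L^6}\le C\e^2\|\nabla w\|^2 .
\]
Hence $w=0$ in $B_L$. Since $w$ is smooth near $r=L$, its Cauchy data vanish there.

Let primes denote the norms with weight $\sigma-1$. In the wave zone $|\partial\g|'_{3/2}\le C|\partial\g|_{1/2}\le Cr^{-7/4}$. By (\ref{pr}),
\[
|r^2f|_0'\le C\e^2\bigl(|w|_1'+|\mathsf Dw|_0'\bigr),
\]
and the right side is square integrable because $\g\in X$. Lemma~\ref{wave} shows first that $[w]'$ is finite, and then that $[w]'\le C\e^2[w]'$. So $w=0$ in the wave zone too, and Proposition~\ref{field} is proved. \prfe

\section{$id-K$ is an isomorphism}
We return to a single star. For $\xi=(v,\zeta)\in Z$ and $y\in D$ let
\[
\dot V_\xi(y):=\int_{B_{r_1}}\frac{F'(u_0(x))\,v(x)}{|y-x|}\,dx+\int_{[r_1,r_*]}\int_{S^2}\frac{r^2\zeta(r\theta)}{|y-r\theta|}\,d\theta\,d\mu(r),
\qquad K\xi:=\iota\dot V_\xi^\sharp .
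\]
The function $\dot V_\xi$ is $C^1$ near $0$, so the definition makes sense.

\begin{prop}\label{iso}
For small $\xi$ the densities $\rho_\xi$ are uniformly bounded, $\xi\mapsto\rho_\xi\in L^6$ is continuous, and (\ref{lin}) and (\ref{l1}) hold. The operator $K:Z\to Z$ is compact, and $id-K$ is an isomorphism.
\end{prop}

\assertion{1}{The statements on $\rho_\xi$ hold, and $K$ is compact.}
\prf The function $F^{\rm in}$ is Lipschitz on the range of $u_0+v$, and $\mu$ is finite. Hence $\rho_\xi$ is bounded and $\|\rho_\xi-\rho_{\tilde\xi}\|_{L^1}\le C\|\xi-\tilde\xi\|$, which gives continuity in $L^6$. On $B_{r_1/2}$ we have $|\rho_\xi-\rho_0|\le C\|\xi\|$, and (\ref{l1}) follows.

For (\ref{lin}) we treat the two parts of $\rho_\xi$ separately. The difference
\[
F^{\rm in}(u_0+v)-F^{\rm in}(u_0)-{\bf 1}_{B_{r_1}}F'(u_0)v
\]
is $O(\|v\|)$ everywhere, and it is uniformly $o(\|v\|)$ outside a shell of width $O(\|v\|)$ about $|y|=r_1$. So it is $o(\|v\|)$ in $L^6$, and its potential is $o(\|v\|)$ in $C^1(D)$. The outer layers contribute to $V[\rho_\xi]-V[\rho_0]-\dot V_\xi$ the term
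\begin{equation}\label{layer}
\int_{[r_1,r_*]}\int_{S^2}\int_r^{r+\zeta(r\theta)}\Bigl(\frac{s^2}{|y-s\theta|}-\frac{r^2}{|y-r\theta|}\Bigr)ds\,d\theta\,d\mu(r).
\end{equation}
The map which sends $(s,y)\in[r_1/2,r_*+1]\times D$ to the function $\theta\mapsto s^2/|y-s\theta|$ is bounded in $L^{3/2}(S^2)$ and continuous almost everywhere in $\theta$. It is therefore uniformly continuous with values in $L^1(S^2)$. We take absolute values in (\ref{layer}) and enlarge the inner interval to $|s-r|\le\|\zeta\|$. This shows that (\ref{layer}) is $o(\|\zeta\|)$, uniformly on $D$. The same is true of its gradient at $y=0$, where the kernel is smooth. This proves (\ref{lin}).

The uniform continuity also shows that the functions $\dot V_\xi$ with $\|\xi\|\le1$ are bounded and equicontinuous, and their gradients at $0$ are bounded. So $K$ is compact by the Arzel\`a-Ascoli theorem. \prfe

\assertion{2}{$id-K$ is one-to-one, and hence an isomorphism.}
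\prf We adapt the argument of \cite[Sect.~4]{R}. Let $\xi=K\xi$ and $f:=\dot V_\xi^\sharp$. Then $v=f$ and $\zeta=f/|u_0'|$, so that
\[
\dot V_\xi(y)=\int_{[0,r_*]}\int_{S^2}\frac{s^2f(s\theta)}{|u_0'(s)|\,|y-s\theta|}\,d\theta\,d\mu(s).
\]
Let $\phi(r)$ be the coefficient of $f(r\,\cdot)$ with respect to a spherical harmonic of degree $\ell$. Since $f(y)=O(|y|)$, the function $\psi:=\phi/|u_0'|$ is bounded by (\ref{u0}). Write $r_<:=\min(r,s)$ and $r_>:=\max(r,s)$.

For $\ell\ge2$ the multipole expansion of the Newtonian kernel gives
\[
\phi(r)=\frac{4\pi}{2\ell+1}\int\frac{r_<^\ell}{r_>^{\ell+1}}\,s^2\psi(s)\,d\mu(s).
\]
The density $\rho_0$ is the superposition of the homogeneous balls $B_s$ with weight $d\mu(s)$. Adding their fields we obtain
\[
|u_0'(r)|=\frac{4\pi}3\int\frac{r_<}{r_>^2}\,s^2\,d\mu(s).
\]
Hence $\|\psi\|_\infty\le\frac3{2\ell+1}\|\psi\|_\infty$, and $\psi=0$.

For $\ell=0,1$ the subtraction of the affine part of $\dot V_\xi$ leads to
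\[
\phi(r)=\frac{4\pi}{2\ell+1}\int_{]0,r[}\Bigl(\frac{s^\ell}{r^{\ell+1}}-\frac{r^\ell}{s^{\ell+1}}\Bigr)s^2\psi(s)\,d\mu(s),
\]
and thus
\[
|\phi(r)|\le4\pi\int_{]0,r[}(r-s)\,|\phi(s)|\,\frac{d\mu(s)}{|u_0'(s)|}.
\]
The measure $d\mu/|u_0'|$ is finite. If $\phi$ vanishes on $[0,r']$, this inequality shows that it vanishes on a further interval of fixed length. Since $\phi(0)=0$, it vanishes identically. Therefore $f=0$ and $\xi=0$, and the Fredholm alternative completes the proof. \prfe

\section{The quadrupole formula}
We keep the notation of Section~3. Since $\bar h=-\e^2\g$, part (iv) of the Theorem is a consequence of the following result.

\begin{prop}\label{quad}
Let $\g$ be the solution from Proposition~\ref{field}, and assume (\ref{hyd}). Put
\[
\g_Q^{ij}:=-\frac{\e^2}r\bigl(\ddot I^{ij}(t-\e r)+\ddot I^{ij}(t+\e r)\bigr).
\]
Then in the wave zone, for every $n\ge0$,
\[
|\partial^n\g|\le C_n\e^{3/4+n},\qquad |\partial^n(\g^{ij}-\g_Q^{ij})|\le C_n\e^{7/2+n}.
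\]
\end{prop}

Let $\tau:=16\pi|g|T+\e^2\cN(\g)$, so that $\g=\cG\tau$. Since $w=0$, we have $\dv_\nu\tau=0$. From (\ref{nl}) and the form of $T$,
\begin{equation}\label{tau}
\|\tau^{ij}\|_{(2)}+\|\tau^{00}-16\pi\rho\|_{(2)}+\|{\bf 1}_{\{r>a/2\}}\tau\|_{(2)}\le C\e^2 .
\end{equation}
Let $\chi_L(x):=\chi_1(|x|/L)$, where $\chi_1$ is smooth, equals $1$ on $[0,1/2]$, and vanishes near $[1,\infty[$. Put $\tau_1:=\chi_L\tau$. Recall that $L$ is comparable to $1/\e$.

\assertion{1}{$[\g-\cG_0\tau_1]\le C\e^{7/2}$.}
\prf By (\ref{tau}), $\|\tau-\tau_1\|_Y\le C\e^2L^{-3/4}$. Hence $[\cG(\tau-\tau_1)]\le C\e^2L^{-3/2}$. The difference $\cG\tau_1-\cG_0\tau_1$ is the continuation of the correction $\Theta$ which belongs to
\[
\mathsf b^\alpha=-(\dv_\nu\cG_0\tau_1)^\alpha=-\cG_0\bigl(\tau^{\alpha j}\partial_j\chi_L\bigr)\quad\mbox{on}\ \partial B_L .
\]
The last source has $\|\cdot\|_{(5/4)}$ norm at most $C\e^2L^{-7/4}$. Lemma~\ref{near} and (\ref{trace}) give $|\mathsf b|_{1/2}(L)\le C\e^2L^{-5/2}$. By (\ref{theta}), (\ref{trace}), and Lemma~\ref{wave}, we obtain $[\cG\tau_1-\cG_0\tau_1]\le C\e^2L^{-3/2}$. \prfe

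\assertion{2}{$[\cG_0\tau_1^{ij}-\g_Q^{ij}]\le C\e^{7/2}$.}
\prf To the part of $\tau_1^{ij}$ of degree $\ell\ge1$ we apply Lemma~\ref{near} with $\lambda=1$, take the trace at $r=L$, and use Lemma~\ref{wave}. By (\ref{tau}) its contribution to $[\cG_0\tau_1^{ij}]$ is at most $C\e^2L^{-3/2}$.

The part of degree zero splits into eigenfields $f_m$ of $-\cL^2$ with $m\le2$. For $r\ge L$,
\[
\cG_0f_m=-\frac{\cos m\nu r}{4\pi r}\int\frac{\sin m\nu|y|}{m\nu|y|}\,f_m(y)\,dy ,
\]
where the fraction in the integral is $1$ if $m=0$. Replacing this fraction by $1$ changes the integral by at most
\[
C\nu^2\int_{B_L}|y|^2|f_m|\,dy\le C\nu^2\e^2L^{3/2}\le C\e^{5/2}.
\]
Thus, up to an error $O(\e^{7/2})$ in the norm $[\cdot]$,
\begin{equation}\label{mono}
\cG_0\tau_1^{ij}=-\frac{S^{ij}(t-\e r)+S^{ij}(t+\e r)}{8\pi r},\qquad S^{ij}(t):=\int\tau_1^{ij}(t,y)\,dy .
\end{equation}

From $\dv_\nu\tau=0$ we get $\partial_0^2\tau^{00}=\partial_i\partial_j\tau^{ij}$. We test this with $\chi_Ly^iy^j$. The terms in which $\chi_L$ is differentiated are bounded by $C\int_{L/2<r<L}|\tau|\le C\e^2L^{-1/2}$. Hence
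\[
2S^{ij}=\partial_0^2\int\chi_L\,y^iy^j\tau^{00}\,dy+O(\e^{5/2}).
\]
By (\ref{tau}) the last integral equals $16\pi I^{ij}+O(\e^2L^{3/2})$. Both the integral and $I^{ij}$ are spatially constant tensors which are invariant under $k$, and on such tensors $\partial_0^2=\nu^2\cL^2$ has norm at most $4\nu^2$. Therefore $S^{ij}=8\pi\e^2\ddot I^{ij}+O(\e^{5/2})$. Inserting this into (\ref{mono}) proves the assertion. \prfe

It remains to pass to pointwise bounds. In the wave zone $\sigma\ge2$, so $[f]$ bounds all angular and time derivatives of $f$ and $\mathsf Df$, in the variables $x^\alpha/L$. We have $[\g]\le C\e^{3/4}$. Solving (\ref{red}) for $\mathsf D^2\g$ and differentiating yields the first estimate of the proposition. It implies $|\partial^n(r^2\tau)|\le C_n\e^{7/2+n}$. Since $\Box(\g^{ij}-\g_Q^{ij})=\tau^{ij}$ in the wave zone, the second estimate follows in the same way from Assertions 1 and 2. \prfe

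\section{Asymptotically flat data}
Our last result removes the waves far from the stars at a small cost in mass.

\smallskip
\noindent{\bf Corollary:}
{\em Let $0<\omega<\omega_0$, $\theta>0$, and integers $n\ge1$, $s\ge2$ be given. For large $c$ there are initial data for (\ref{ee}) on $\R^3$ with the following properties. On some ball they are the data of a solution from the Theorem, and the domain of dependence of this ball contains both stars for $|t|\le2\pi n/\omega$. Outside the ball they are vacuum data of class $H^s_{loc}\times H^{s-1}_{loc}$. Outside a larger ball they are Schwarzschild data of mass $(1+\theta)\int\rho\,dx$.}

\smallskip
\prf We use the gluing theorem of {\sc Mao}, {\sc Oh}, and {\sc Tao} \cite[Thm.~1.7]{MOT}, which sharpens a result of {\sc Czimek} and {\sc Rodnianski}. It provides $\e_o,\mu_o>0$ with the following property. Take solutions $(\bar g,\bar k)\in H^s\times H^{s-1}$ of the vacuum constraints on $1<r<2$ and on $32<r<64$. Let $\Delta E,\Delta P,\Delta C,\Delta J$ be the differences, outer minus inner, of their charges. These are the ADM surface integrals for energy, momentum, center of mass, and angular momentum, averaged over each annulus. Suppose that
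\[
2|\Delta P|<\Delta E<\e_o^2,\qquad|\Delta C|+|\Delta J|<\mu_o\Delta E,
\]
and that the squared $H^s\times H^{s-1}$ distances of the two solutions from the flat data add up to less than $\mu_o\Delta E$. Then both are restrictions of one solution in $H^s\times H^{s-1}$ on $1<r<64$.

Let $R':=(4\pi n+1)c/\omega$, and apply the Theorem with $R=2R'$. Causal curves have coordinate speed less than $2c$. So the domain of dependence of $B_{R'}$ contains the set $|x|+2c|t|<R'$, and with it the stars for $|t|\le2\pi n/\omega$.

Let $(\bar g,\bar k)$ be the data induced on $t=0$. By the divergence theorem, the charges $E$ and $C$ on a sphere are the integrals of $\frac12(\partial_i\partial_j\bar g_{ij}-\Delta\bar g_{ii})$ against $1$ and $x^l$ over the enclosed ball. Likewise $P$ and $J$ are the integrals of $\partial_j(\bar k_{ij}-\delta_{ij}\bar k_{ll})$ against the Euclidean Killing fields. By the constraint equations, these two expressions equal $8\pi\e^2\rho+O(\e^4)$ and $O(\e^3)$ on the stars, and zero elsewhere, up to errors bounded by $C\e^4(|\g||\partial^2\g|+|\partial\g|^2)$. Since $\g$ is bounded in $X$, these errors are $O(\e^4)$ in $L^1(B_R)$.

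Now rescale lengths by $1/R'$, which divides $E,P$ by $R'$ and $C,J$ by $R'^2$. Put $\mathsf m:=\e^2\int\rho\,dx/R'$, a quantity comparable to $\e^3$. On $1<r<2$ we obtain
\[
E=8\pi\mathsf m+O(\e^5),\qquad |P|+|C|+|J|=O(\e^4).
\]
By Proposition~\ref{quad} the data there are at distance $O(\e^{11/4})$ from the flat ones. On the outer annulus we take isotropic Schwarzschild data with mass parameter $(1+\theta)\mathsf m$. They are at distance $O(\e^3)$ from the flat data, their energy is $8\pi(1+\theta)\mathsf m+O(\e^6)$, and their other charges vanish. Thus $\Delta E$ is comparable to $\e^3$, and all hypotheses hold for small $\e$. We glue, continue by the Schwarzschild data, and scale back. \prfe

\end{document}
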